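\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\oo{\mathcal{O}}
\def\R{\mathcal{R}}
\def\W{\mathcal{W}}
\def\G{\mathcal{G}}
\def\AS{\mathcal{L}_{\psi}}
\def\sym{\operatorname{Sym}}
\def\sgn{\operatorname{sgn}}
\def\dv{\operatorname{div}}
\def\disc{\operatorname{disc}}

\begin{document}

\title[Prime values of inseparable polynomials]{Hilbert schemes, wild monodromy, and prime values of inseparable polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conrad, Conrad and Gross found that the Bateman--Horn prediction can fail for inseparable polynomials over $\F_q[t]$, and they conjectured a corrected formula involving an average of the M\"obius function. We prove their conjecture, with a power saving, whenever $q$ is large in terms of the degree of the polynomial. The main step is a vanishing theorem for the cohomology of the variety of divisors of polynomial values. We obtain it by mapping this variety to Hilbert schemes of points on a curve, and by using interpolation to separate its wild ramification at infinity into independent pieces.
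\end{abstract}

\maketitle

\section{Introduction}

The Bateman--Horn conjecture \cite{BH} predicts how often an irreducible polynomial takes prime values. To state its analogue over a finite field $\F_q$ of characteristic $p$, let $f(t,u)\in\F_q[t,u]$ be irreducible, of degree $d>0$ in $u$, and write $f(B)=f(t,B(t))$. For large $N$, the values $f(B)$ with $B\in\F_q[t]$ of degree $N$ all have the same degree $n$. Let $\Pi_f(N)$ be the number of these $B$ for which $f(B)$ is irreducible. The prediction is
$$\Pi_f(N)\sim\mathfrak S(f)\,\frac{(q-1)q^N}{n},\qquad
\mathfrak S(f)=\prod_{\wp}\frac{1-\omega(\wp)/|\wp|}{1-1/|\wp|}.$$
Here $\wp$ runs over the monic primes in order of degree, $|\wp|=q^{\deg\wp}$, and $\omega(\wp)$ is the number of roots of $f$ modulo $\wp$. One assumes that $\omega(\wp)<|\wp|$ for all $\wp$, which is automatic if $q>d$.

For $f$ separable in $u$ the prediction is believed to be correct. Entin \cite{En} proved a version with $N$ fixed and $q\to\infty$. For fixed $q$, a large enough power of an odd prime, Sawin and Shusterman proved the twin prime asymptotic \cite{SS1} and the quadratic case \cite{SS2}; see also \cite{GWX} for recent work on Landau's problems. For inseparable $f$ the prediction is false. Swan \cite{Sw} noticed that $B^8+t^3$ is reducible for every $B\in\F_2[t]$, although there is no local obstruction. Conrad, Conrad and Gross traced such failures to a bias in the M\"obius function $\mu$.

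\begin{fact}[{\cite[Sections 4 and 5]{CCG}}]\label{period}
Suppose that $f$ is a polynomial in $u^p$, and in $u^4$ if $p=2$. There is a nonzero $M\in\F_q[t]$ such that, for $B$ of large degree, $\mu(f(B))$ depends only on $B$ modulo $M$, on $\deg B$ modulo $4$, and on the leading coefficient of $B$.
\end{fact}

For such $f$ they introduced the correction factor
$$\Lambda_f(N)=1-\frac{\sum\mu(f(B))}{\sum|\mu(f(B))|},$$
where both sums run over the $B$ of degree $N$ with $f(B)$ prime to $M$. For large $N$ it is periodic in $N$ and independent of the choice of $M$. Their conjecture \cite[Conjecture 6.2]{CCG} is that
$$\Pi_f(N)\sim\Lambda_f(N)\,\mathfrak S(f)\,\frac{(q-1)q^N}{n}\qquad(?)$$
The inseparable case is explicitly left aside in \cite{SS2}, and we know of no $f$ for which this formula has been proved, except in degrees where both sides vanish. We prove it for all $f$, provided that $q$ is large in terms of $d$.

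\begin{theorem}\label{main}
Let $f\in\F_q[t,u]$ be irreducible, of degree $d>0$ in $u$. Suppose that $f$ is a polynomial in $u^p$, and in $u^4$ if $p=2$. If $q\ge(28d)^{360d^3}$, then
$$\Pi_f(N)=\Lambda_f(N)\,\mathfrak S(f)\,\frac{(q-1)q^N}{n}+O_f\bigl(q^{(1-\delta)N}\bigr),\qquad \delta=\frac1{121d^2}.$$
\end{theorem}

Thus the M\"obius bias is the only correction needed. The simplest example, $f=u^p+t$, already shows both of its effects.

\begin{corollary}\label{ex}
Let $q\equiv1\pmod4$ and $q\ge(28p)^{360p^3}$. The number of monic irreducible polynomials in $\F_q[t]$ of degree $pN$ with derivative $1$ is zero for even $N$. For odd $N$ it is asymptotic to $2q^N/(pN)$.
\end{corollary}

Our starting point is an idea of Manolescu \cite{Ma}. He showed that a solution of a polynomial identity such as $AD=U^2+V^2+P$ is a point of a Hilbert scheme: the roots of $A$ give one coordinate of a finite subscheme, and $U,V$ interpolate the others. For a hyperelliptic curve, this identifies the solutions of $AD-B^2=P$ with an open subset of a symmetric product \cite[Sections 2.4 and 7.1]{Ma}. (Related constructions appear in \cite{AH} and \cite{Mu}.) We apply the idea to the identity $AD=f(B)$.

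After restricting $B$ to a residue class, we may assume that
\begin{equation}\label{E}
f\text{ and }\partial_tf\text{ have no common zero over }\overline{\F}_q.
\end{equation}
Then $f(B)$ is always squarefree. Let $X_k$ be the variety of pairs $(A,B)$ of monic polynomials with $\deg A=k$, $\deg B=N$ and $A\mid f(B)$. Permuting the roots of $A$ defines a sign local system $\sgn$ on $X_k$. If the curve $f=0$ has $r$ geometric components, let $X\subset X_k$ be the open and closed subset where $A$ has $k/r$ roots on each of them.

\begin{theorem}\label{van}
Let $f$ be as in Theorem~\ref{main}, with $q$ arbitrary, and assume \eqref{E}. If $N$ is large and $N<k<n-N$, then
$$H^i_c(X_{\overline{\F}_q},\sgn)=0\quad\text{for}\quad i>2N-\lfloor N/(30d^2)\rfloor.$$
\end{theorem}

In the sieve for primes, the divisors with $k\le N$ produce the Bateman--Horn term, and those with $k\ge n-N$ produce the correction. Theorem~\ref{van} disposes of all the others.

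The difficulty is that $X$ is an unramified cover of affine space, so that all its monodromy comes from wild ramification at infinity. We use the Hilbert scheme picture twice. It supplies ample divisors, with which we move the cohomology to a small subvariety at infinity. It also supplies local models there, in which different groups of roots of $f(B)$ become independent. The plan of combining Artin's vanishing theorem with local product decompositions at the boundary is due to Sawin and Shusterman \cite{SS2,SS3}. In our case there are too many wildly ramified groups of roots for interpolation to separate them all. We handle most of them by a stationary phase argument instead.

Some questions remain. Our method says nothing about small $q$, where the conjecture is still open. We also do not treat polynomials in $u^2$ in characteristic two that are not polynomials in $u^4$; these are outside the scope of Fact~\ref{period}. Finally, it would be interesting to count simultaneous prime values of polynomials with different degrees of inseparability.

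\section{Divisors of polynomial values and Hilbert schemes}

Here we compactify $X$ and construct the local models. Put $\F=\overline{\F}_q$, and write
$$f=\sum_{i=0}^d f_i(t)u^i=g(t,u^P),$$
with $P$ the largest possible power of $p$. Then $g(t,w)$ is irreducible and separable in $w$. Our hypothesis on $f$ says exactly that $P\ge3$. We set $a=\deg f_d$, so that $n=dN+a$.

Until the end of Section~\ref{sec:van} we keep the assumptions of Theorem~\ref{van}. We also assume that $r$ divides $k$, since otherwise $X$ is empty. We work over an algebraically closed field $K\supset\F$, to be chosen in Section~\ref{sec:Q}; the cohomology does not depend on it. All sheaves have $\overline{\mathbb Q}_\ell$ coefficients, with $\ell\ne p$.

\subsection{The cover of roots.}
Let $V=H^0(\PP^1,\oo(N))$ be the space of polynomials of degree at most $N$. Let $z=z(B)$ be the coefficient of $t^N$, which we regard as the value of $B$ at $\infty$. Set
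$$F(B)=\sum_i f_iB^iz^{d-i}\in H^0(\PP^1,\oo(n)).$$
This is $z^df(B/z)$ if $z\ne0$, and $f_dB^d$ if $z=0$. The monic polynomials form the affine chart $\A=\{z\ne0\}$ of $\PP=\PP(V)$.

Since $\partial_uf=0$, the derivative of $f(B)$ is $(\partial_tf)(B)$. By \eqref{E}, the roots of $f(B)$ therefore form a finite \'etale cover of $\A$ of degree $n$. Let $\R$ be its permutation local system. The map $X_k\to\A$ is finite \'etale as well, and the direct image of $\sgn$ is $\bigwedge^k\R$. We let $\bar X$ be the normalization of $\PP$ in $X$.

\subsection{Two maps to symmetric products.}
Over $\F$, the polynomial $g$ is a product of $r$ conjugate irreducible factors. Let $C$ be the smooth projective model of the first factor. By \eqref{E} the affine curve $g=0$ is smooth. A root $t_0$ of $f(B)$ gives the point $(t_0,B(t_0)^P)$ on it. The roots of $A$ and of the cofactor $f(B)/A$ that land on the first component define maps
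$$\alpha:X\to\sym^{k/r}C,\qquad\alpha':X\to\sym^{(n-k)/r}C$$
to Hilbert schemes of points on $C$.

\begin{lemma}\label{fib}
The maps $\alpha$ and $\alpha'$ extend to $\bar X$. Their fibers have dimension at most $N+1-(N-a)/d$.
\end{lemma}

\begin{proof}
Let $F^{(1)}$ be the analogue of $F$ for the first factor. The pairs $([B],E)\in\PP\times\sym^{k/r}C$ with $t_*E\le\dv F^{(1)}(B)$ form a finite scheme over $\PP$. Since $\bar X$ is normal, $\alpha$ extends. When $z=0$, the section $F^{(1)}(B)$ is $B^{d/r}$ times a fixed polynomial of degree $a/r$. Hence $\dv B$ contains a divisor determined by $E$, of degree at least $(k-a)/d$. So a fiber of $\alpha$ meets $z=0$ in dimension at most $N-(k-a)/d$, and the fiber itself has dimension at most one more. We conclude because $k>N$. The same argument applies to $\alpha'$.
\end{proof}

\subsection{Local models.}
Let $\pi$ be a divisor of $P$. A superscript $(\pi)$ on a form, or on its divisor, means that the coefficients are raised to the power $\pi$. Thus $\beta=B^{(\pi)}$ satisfies $\beta(t^\pi)=B(t)^\pi$. We write $V_\pi$ for the space of the polynomials $\beta(s)$, where $s=t^\pi$. The map $V\to V_\pi$ is a universal homeomorphism. Only $P$-th powers of $B$ and $z$ occur in $F$, so $F(B)=F_\pi(\beta)$ for a polynomial map $F_\pi$.

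Let $Y^\pi_e$ be the scheme of pairs $(E,b)$, where $E\in\sym^e\PP^1$ and $b$ is a section of $\oo(N)$ on the subscheme $E^{(\pi)}+\infty$, subject to
$$F_\pi(b)|_E=0.$$
The condition makes sense because $t\mapsto t^\pi$ maps $E$ into $E^{(\pi)}$. The value $b(\infty)$ plays the role of $z^\pi$, and defines a map $Y^\pi_e\to\A^1$. For $\pi=1$, $b(\infty)=1$ and $\infty\notin E$, we get the space of pairs $(A,\,B\bmod A)$ with $A\mid f(B)$. This is the analogue for the curve $f=0$ of the open subsets in \cite{Ma}.

\begin{proposition}\label{model}
Let $\beta_0\in V_\pi$ be nonzero. Let $E$ be a subdivisor of $\dv F_\pi(\beta_0)$ that is disjoint from the rest of this divisor and has degree $e\le N$.

(i) On an \'etale neighborhood of $\beta_0$, the divisor $E$ extends to a family of subdivisors, and restricting $\beta$ defines a smooth map to $Y^\pi_e$. Its vertical tangent space at $\beta_0$ consists of the sections that vanish on $E^{(\pi)}+\infty$.

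(ii) Suppose that $E=E_0+\dots+E_m$ is a disjoint sum, with $\infty\notin E_j$ for $j\ge1$. Near the image of $\beta_0$, the scheme $Y^\pi_e$ is \'etale locally the fiber product over $\A^1$ of the $Y^\pi_{\deg E_j}$.
\end{proposition}

\begin{proof}
Addition of divisors on $\PP^1$ is \'etale at disjoint pairs. Hence the scheme $I$ of pairs $(E',\beta)$ with $F_\pi(\beta)|_{E'}=0$ is \'etale over $V_\pi$ at $(E,\beta_0)$. Since $e\le N$, Hermite interpolation shows that
$$V_\pi\to H^0\bigl(E'^{(\pi)}+\infty,\oo(N)\bigr)$$
is a surjection of vector bundles over $\sym^e\PP^1$. The map $I\to Y^\pi_e$ is a base change of this surjection, which proves (i). Part (ii) follows from the Chinese remainder theorem.
\end{proof}

\section{Monodromy at infinity}

We now describe $\R$ near a point of the hyperplane $z=0$. Simple roots of $B$ give Artin--Schreier covers, and roots of high multiplicity give alternating groups.

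\subsection{Nearby cycles.}
Let $\Delta$ be the strict henselization of the $z$-line at $0$, and let $\bar\eta$ be a geometric point over its generic point $\eta$. Let $T$ be of finite type over $\Delta$, and let $y$ be a closed point of the special fiber. The Milnor fiber at $y$ is $T_{(y)}\times_\Delta\bar\eta$, where $T_{(y)}$ is the strict localization. We write $\Psi_y(\mathcal F)$ for its cohomology with coefficients in a sheaf $\mathcal F$. This complex lies in nonnegative degrees. It is unchanged by finite extensions of $\Delta$, by universal homeomorphisms, and by smooth pullback. We need two further properties. Fix a nontrivial character $\psi$ of $\F_p$, and let $\AS$ be the Artin--Schreier sheaf.

\begin{fact}[Gabber; {\cite[Th\'eor\`eme 4.7]{Il}}]\label{kun}
On a fiber product $T_1\times_\Delta T_2$ we have
$\Psi_{(y_1,y_2)}(\mathcal F_1\boxtimes\mathcal F_2)=\Psi_{y_1}(\mathcal F_1)\otimes\Psi_{y_2}(\mathcal F_2)$.
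\end{fact}

\begin{fact}[{\cite[Th\'eor\`eme 1.3.1.2]{La}}]\label{lau}
Let $\epsilon$ be a nonzero element of the maximal ideal of a finite extension of $\Delta$. On the affine line over this extension, with coordinate $x$, we have $\Psi_y(\AS(x/\epsilon))=0$ for every $y$.
\end{fact}

\subsection{Clusters and branches.}
Fix a nonzero $B_0\in V$ with $z(B_0)=0$. Let $\oo$ be the strictly henselian local ring of $V$ at $B_0$. Over $\oo$, the divisor of $F(B)$ is a disjoint sum of {\bf clusters}, one for each zero $x\in\PP^1$ of $f_dB_0^d$. Accordingly $\R=\bigoplus_x\R_x$ over $\oo[1/z]$.

Let $\Sigma_0$ consist of $\infty$ and the zeros of $f_d\disc_w(g)$. Near a point $x\notin\Sigma_0$ we can write $g=f_d\prod_i(w-v_i(t))$. The values $v_i(x)$ are distinct, and $v_i'(x)\ne0$ by \eqref{E}. The cluster at $x$ is then the sum of the {\bf branches}
\begin{equation}\label{branch}
B(t)^P=z^Pv_i(t).
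\end{equation}
Each branch has degree $Pe$, where $e$ is the order of $B_0$ at $x$. The branches are disjoint where $z\ne0$, so $\R_x=\bigoplus_i\R_{x,i}$.

\subsection{Simple roots.}
Put $\theta=1/(P-1)$. A power with exponent $\theta$ denotes a chosen $(P-1)$-th root; for units of $\oo$ such roots exist in $\oo$. Extend $\Delta$ by an element $\epsilon$ with $\epsilon^{P-1}=z^P$, and set
$$\gamma_i=v_i\,(v_i')^{-1-\theta}.$$

\begin{lemma}\label{simple}
Let $x\notin\Sigma_0$ be a simple root of $B_0$, and let $t_x\in\oo$ be the nearby root of $B$. On the Milnor fiber,
$$\R_{x,i}\cong\bigoplus_{\kappa\in\F_P}\AS\bigl(\kappa\,\gamma_i(t_x)B'(t_x)^{P\theta}/\epsilon\bigr).$$
\end{lemma}

\begin{proof}
Put $y=t-t_x$ and $B=yU$. Equation \eqref{branch} becomes $y^P=z^Ph$, with $h=v_i/U^P$. It defines a henselian local ring $\oo'$, free of rank $P$ over $\oo$, with special fiber $K[y]/(y^P)$. Write $h=h_0+h_1y+y^2h_2$ with $h_2\in\oo'$ and
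$$h_0=v_i(t_x)B'(t_x)^{-P},\qquad h_1=v_i'(t_x)B'(t_x)^{-P}.$$
Since $h_1$ is a unit and $P\ge3$, Hensel's lemma gives $\xi\in\oo'$ with
$$y^{P-2}h\,\xi^P-h_1\xi+h_2=0.$$
The element $\tilde y=y+y^2\xi$ generates $\oo'$ over $\oo$, by Nakayama's lemma. It satisfies
$$\tilde y^P=z^Ph+z^Py^2(h_1\xi-h_2)=z^P(h_0+h_1\tilde y).$$
So this equation presents $\oo'$. The substitution $\tilde y=\epsilon h_1^\theta Y$ turns it into
$$Y^P-Y=h_0h_1^{-1-\theta}/\epsilon=\gamma_i(t_x)B'(t_x)^{P\theta}/\epsilon.$$
This is an $\F_P$-torsor, and we decompose it under the characters of $\F_P$.
\end{proof}

\subsection{Multiple roots.}
The next proof uses the fact that a $6$-transitive finite permutation group contains the alternating group. This follows from the classification of finite simple groups \cite[Theorem 4.11]{Ca}. Multiple transitivity was used in the same way by Entin \cite{En}.

\begin{lemma}\label{mult}
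Let $x\notin\Sigma_0$ be a root of $B_0$ of order $e\ge6$. If $2\le j\le Pe-2$, then for every $j'$ the local system
$$\textstyle\bigwedge^j\R_{x,1}\otimes\bigwedge^{j'}(\R_x/\R_{x,1})$$
has no nonzero section on the Milnor fiber.
\end{lemma}

\begin{proof}
Let $\mathrm{Alt}$ be the alternating group of the first branch, acting trivially on the other branches. For any set of $j$ roots in the first branch, take a transposition inside the set and one outside it. Their product lies in $\mathrm{Alt}$ and negates the corresponding basis vector of $\bigwedge^j$. So our local system has no $\mathrm{Alt}$-invariants, and it suffices to show that the monodromy of $\R_x$ on the Milnor fiber contains $\mathrm{Alt}$. This monodromy group is normal in the monodromy group over $\oo[1/z]$. The quotient is a quotient of $\mathrm{Gal}(\bar\eta/\eta)$, hence solvable. As $\mathrm{Alt}$ is perfect, we may work over $\oo[1/z]$.

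Translate so that $x=0$, pass to $V_P$, and write $B_0^{(P)}=s^eU(s)$. Consider the ring $K(b_0,\dots,b_{e-1})[[\lambda]]$, with fraction field $K'$. Put $\zeta=\lambda^{Pe-1}$ and
$$\beta=\Bigl(s^e+\sum_{l<e}b_l\lambda^{P(e-l)}s^l\Bigr)U(s)+\zeta\bigl(v_1(0)+s^N\bigr).$$
This polynomial has leading coefficient $\zeta$ and reduces to $B_0^{(P)}$ modulo $\lambda$. Hence the image $H$ of the absolute Galois group of $K'$ in the permutations of the cluster is a subgroup of the monodromy over $\oo[1/z]$. The $i$-th branch consists of the zeros of positive valuation of $\beta(t^P)-\zeta v_i(t)$.

For $i=1$, substitute $t=\lambda y$, divide by $\lambda^{Pe}$, and reduce modulo $\lambda$. We obtain the separable polynomial
$$U(0)\Bigl(y^{Pe}+\sum_{l<e}b_ly^{Pl}\Bigr)-v_1'(0)y.$$
So $H$ acts on the first branch through the Galois group of this polynomial over $K(b_0,\dots,b_{e-1})$. Any $e$ distinct values of $y$ are roots for exactly one choice of the $b_l$, by the Vandermonde determinant. The variety of polynomials with $e$ distinct marked roots is therefore irreducible, and the Galois group is $e$-transitive. Thus it contains the alternating group, and $\mathrm{Alt}$ is a composition factor of $H$.

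For $i\ne1$, the constant term has valuation $Pe-1$. The coefficient of $t^l$ has valuation at least $Pe-l$ for $0<l<Pe$, and that of $t^{Pe}$ is a unit. By the Newton polygon, all roots in the branch have valuation $1-1/(Pe)$. So inertia acts nontrivially on the branch, and the image of $H$ there has a nontrivial solvable normal subgroup. This image is then neither the alternating nor the symmetric group on $Pe$ letters, and it cannot have $\mathrm{Alt}$ as a composition factor.

It follows that $\mathrm{Alt}$ is a composition factor of the subgroup of $H$ that fixes all the other branches pointwise. This subgroup acts faithfully on the first branch, so it contains $\mathrm{Alt}$.
\end{proof}

\section{A choice of linear section}\label{sec:Q}

A typical $B_0$ has about $N$ simple roots, and their clusters have total degree about $dN$. This is far too large for Proposition~\ref{model}. We shall prescribe most of the roots of $B_0$ in such a way that the phases coming from Lemma~\ref{simple} have no critical points. Set
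\begin{equation}\label{param}
m=\Bigl\lfloor\frac N{30d^2}\Bigr\rfloor,\qquad L=\Bigl\lfloor\frac{N-(6P+1)m}3\Bigr\rfloor.
\end{equation}
Note that $(6P+1)m\le7dm$ and $N-3L\le7dm+2$.

\subsection{The coefficients of the phases.}
Choose a connected finite \'etale cover of $\PP^1_\F-\Sigma_0$ on which all the $v_i$ and $(v_i')^\theta$ are regular functions. Let $\Gamma$ be the $\F_P$-span of the $\gamma_i$. It is a finite set of functions on the cover. We evaluate them near a point of the line by choosing a lift of that point.

The {\bf level} of a nonzero $c\in\Gamma$ is the largest divisor $\pi$ of $P$ such that $c$ is a $\pi$-th power. If $\pi$ divides the level, then $c(t)=\tilde c(t^\pi)$, where $\tilde c$ is a regular function on an \'etale cover of an open subset of the $s$-line, defined over $\F$. For $\pi<P$, the derivative $\tilde c\,'=d\tilde c/ds$ is identically zero if and only if the level is larger than $\pi$.

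Enlarge $\Sigma_0$ to a finite set $\Sigma\subset\PP^1(\F)$ with the following property: each of the finitely many functions $c(t)$ and $\tilde c\,'(t^\pi)$ is either identically zero or has no zero over the complement of $\Sigma$.

\subsection{Triples of roots.}
Let $K$ be an algebraic closure of $\F(\xi_1,\xi_2,\xi_3)((\varpi))$, with its $\varpi$-adic absolute value. We abbreviate $\F(\xi_1,\xi_2,\xi_3)$ to $\F(\xi)$. Choose distinct points $x_1,\dots,x_m,y_1,\dots,y_L\in\F-\Sigma$, and put
$$\rho_{l,j}=y_l+\varpi^{3^l}\xi_j,\qquad Q(t)=\prod_{l=1}^L\prod_{j=1}^3(t-\rho_{l,j}).$$

Suppose that $B_0\neq0$ is divisible by $Q$ and that $z(B_0)=0$. Scale $B_0$ so that the largest absolute value of its coefficients is $1$. Write $B_0=Q\tau$, with $\tau\in H^0(\oo(N-3L))$. Call $l$ {\bf free} if $\tau$ has no zero in the disk $|t-y_l|<1$. Call the points $\rho_{l,j}$ with $l$ free the {\bf good roots}. They are simple roots of $B_0$.

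Let $E$ be the part of $\dv F(B_0)$ away from the good roots. It does not meet the disks with $l$ free. At most $N-3L$ indices fail to be free, so for large $N$
\begin{equation}\label{small}
\deg E\le a+4d(N-3L)\le a+8d+28d^2m\le N-2.
\end{equation}

\subsection{Absence of critical points.}
Suppose we are given $c_\rho\in\Gamma$ for each good root $\rho$. The associated {\bf phase} is
\begin{equation}\label{phase}
\phi=\sum_\rho c_\rho(t_\rho)B'(t_\rho)^{P\theta}\in\oo.
\end{equation}

\begin{proposition}\label{crit}
Assume that the $c_\rho$ are not all zero, and let $\pi$ be the least level of the nonzero ones. Then $\phi$ descends to an \'etale neighborhood of $\beta_0=B_0^{(\pi)}$ in $V_\pi$. Its differential at $\beta_0$ is nonzero on the space of sections that vanish on $E^{(\pi)}+\infty$.
\end{proposition}

\begin{proof}
Put $\nu=P/\pi$. The element $s_\rho=t_\rho^\pi$ is a simple root of $\beta$, and $\beta'(s_\rho)=B'(t_\rho)^\pi$. Therefore
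$$\phi=\sum_\rho\tilde c_\rho(s_\rho)\beta'(s_\rho)^{\nu\theta},$$
which proves the first claim. In a tangent direction $\dot\beta$, the root $s_\rho$ moves with velocity $-\dot\beta(s_\rho)/\beta_0'(s_\rho)$. Since $\nu\theta=-\nu$ in characteristic $p$, we get
\begin{equation}\label{dphi}
d\phi(\dot\beta)=-\sum_\rho(\beta_0')^{\nu\theta-1}\Bigl[\tilde c_\rho^{\,\prime}\,\dot\beta+\nu\,\tilde c_\rho\Bigl(\dot\beta'-\dot\beta\,\frac{\beta_0''}{\beta_0'}\Bigr)\Bigr],
\end{equation}
with each term evaluated at $\rho^\pi$. The values of $\tilde c_\rho$ and $\tilde c_\rho^{\,\prime}$ here are integral, with residues in $\F$. By the choice of $\Sigma$, each of them is a unit unless the function is identically zero.

We first examine one triple. Fix a free $l$, and write
$$s_{l,j}=\rho_{l,j}^\pi=y_l^\pi+\delta_l\xi_j^\pi,\qquad\delta_l=\varpi^{3^l\pi}.$$
We have $\beta_0=U_l\prod_j(s-s_{l,j})$, where $U_l$ has integral coefficients and $U_l(y_l^\pi)$ is a unit. Hence, at $s_{l,j}$,
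\begin{equation}\label{der}
\beta_0'=\delta_l^2\,U_l\prod_{j'\ne j}(\xi_j-\xi_{j'})^\pi,\qquad
\frac{\beta_0''}{\beta_0'}=\frac{2U_l'}{U_l}+\frac2{\delta_l}\sum_{j'\ne j}(\xi_j-\xi_{j'})^{-\pi}.
\end{equation}
Let $w_j$ be a $(P-1)$-th root of $\prod_{j'\ne j}(\xi_j-\xi_{j'})^P$. The rational function $(w_1/w_2)^{P-1}$ has order $P$ along $\xi_1=\xi_3$. Because $P\ge3$, this order is not divisible by $P-1$, so $w_1/w_2\notin\F(\xi)$. The same holds for the other two ratios. By Kummer theory the $w_j$ are Galois eigenvectors with distinct characters, so they are linearly independent over $\F(\xi)$.

By \eqref{der}, the number $\beta_0'(s_{l,j})^{\nu\theta-1}$ is the product of three factors: one that is independent of $j$ and has absolute value $|\delta_l|^{2(\nu\theta-1)}$, the element $w_j$, and a unit with residue in $\F(\xi)$. Consequently, if $b_1,b_2,b_3\in K$ are integral and their residues lie in $\F(\xi)$ and are not all zero, then
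\begin{equation}\label{nocancel}
\Bigl|\sum_jb_j\,\beta_0'(s_{l,j})^{\nu\theta-1}\Bigr|=|\delta_l|^{2(\nu\theta-1)}.
\end{equation}

Now let $G(s)$ be a polynomial whose divisor on $\A^1$ is the finite part of $E^{(\pi)}$, scaled in the same way as $B_0$. By \eqref{small}, the product of $G$ with any polynomial of degree at most one vanishes on $E^{(\pi)}+\infty$ as a section of $\oo(N)$. For $l$ free, $G(y_l^\pi)$ is a unit, and the three values $G(s_{l,j})$ have the same residue as it.

Suppose that $\pi<P$, so that $\nu=0$ in $K$. Take $\dot\beta=G$. The bracket in \eqref{dphi} is then $\tilde c_\rho^{\,\prime}G$. By \eqref{nocancel}, the triple $l$ contributes a term of absolute value $|\delta_l|^{2(\nu\theta-1)}$ if one of its coefficients has level $\pi$, and it contributes zero otherwise. The first case occurs at least once. We have $\nu\theta\ne1$, because $p$ divides $\nu$ but not $P-1$. So the nonzero contributions have distinct absolute values, and $d\phi(\dot\beta)\ne0$.

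Suppose that $\pi=P$, so that $\nu=1$. Let $l$ be the largest index for which some coefficient is nonzero, say the one at $\rho_{l,j_0}$. Take $\dot\beta=G\cdot(s-s_{l,j_0})$. By \eqref{der}, the three brackets of the triple $l$, divided by $G(y_l^P)$, are integral with residues in $\F(\xi)$. For $j=j_0$ the residue is that of $\tilde c_\rho$, which is nonzero. So this triple contributes a term of absolute value $|\delta_l|^{2\theta-2}$. For a free $l'<l$ the brackets have absolute value at most $|\delta_{l'}|^{-1}$, so the contribution is at most $|\delta_{l'}|^{2\theta-3}$. This is smaller than $|\delta_l|^{2\theta-2}$, since $|\delta_l|\le|\delta_{l'}|^3$ and $\theta\le1/2$. Again $d\phi(\dot\beta)\ne0$.
\end{proof}

\section{The vanishing theorem}\label{sec:van}

Let $\mathcal K$ be the derived direct image of $\sgn$ under $X\hookrightarrow\bar X$. We first restrict its cohomology to a subvariety at infinity, and then compute the stalks there.

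\subsection{Cutting by ample divisors.}
We use the following form of the Lefschetz theorem, stated for the perverse $t$-structure.

\begin{lemma}\label{lef}
Let $\varphi:T\to T'$ be a morphism of projective $K$-schemes with fibers of dimension at most $h$. Let $H\subset T'$ be an ample divisor, and let $\mathcal F\in{}^pD^{\ge b}(T)$. Then
$$H^i(T,\mathcal F)\to H^i(\varphi^{-1}H,\mathcal F)$$
is injective for $i<b-h$, and the restriction of $\mathcal F$ to $\varphi^{-1}H$ lies in ${}^pD^{\ge b-1}$.
\end{lemma}

\begin{proof}
We have $R\varphi_*\mathcal F\in{}^pD^{\ge b-h}$ by \cite[4.2.4]{BBD}. Since $T'-H$ is affine, $H^i_c(T'-H,R\varphi_*\mathcal F)=0$ for $i<b-h$ by Artin's theorem \cite[4.1.2]{BBD}. Proper base change gives the first claim. The second is \cite[4.1.10]{BBD}, as the complement of $\varphi^{-1}H$ is affinely embedded in $T$.
\end{proof}

Choose a point $x_j^*\in C$ over each of the points $x_j$ of Section~\ref{sec:Q}. Let $Z\subset\bar X$ be the closed subset defined by
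$$\alpha\ge3P\sum_{j=1}^m x_j^*,\qquad\alpha'\ge3P\sum_{j=1}^m x_j^*,\qquad z=0,\qquad Q\mid B.$$

\begin{proposition}\label{inj}
The map $H^i(X,\sgn)\to H^i(Z,\mathcal K)$ is injective for $i<m$.
\end{proposition}

\begin{proof}
Since $X$ is smooth of dimension $N$, we have $\mathcal K\in{}^pD^{\ge N}$. For $x\in C$, the divisors containing $x$ form an ample divisor in $\sym^eC$, isomorphic to $\sym^{e-1}C$. So the first two conditions amount to $6Pm$ successive applications of Lemma~\ref{lef}, with $\varphi=\alpha$ or $\alpha'$. (Both $k/r$ and $(n-k)/r$ exceed $3Pm$, because $r\le d/P$.) By Lemma~\ref{fib}, at each of these steps
$$b-h\ge\frac{N-a}d-6Pm\ge m.$$
The remaining conditions are $z=0$ and the $3L$ equations $B(\rho_{l,j})=0$. They are pulled back from hyperplanes under the finite map to $\PP$. At these steps $h=0$ and $b\ge N-6Pm-3L\ge m$, by \eqref{param}.
\end{proof}

\subsection{The stalks.}

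\begin{proposition}\label{stalk}
For every closed point $y\in Z$, the stalk $\mathcal K_y$ vanishes in degrees less than $m$.
\end{proposition}

\begin{proof}
Let $[B_0]$ be the image of $y$ in $\PP$. We use the good roots and the divisor $E$ attached to $B_0$ in Section~\ref{sec:Q}.

The point $y$ determines a connected component of the pullback of $X$ to the strict localization of $\PP$ at $[B_0]$. On this component, the number $k_x$ of roots of $A$ in the cluster at $x$ is constant, and so is the number in each branch. For $x=x_j$, let the first branch be the one through $x_j^*$. Let $k_{x,1}$ be the number of roots of $A$ in it, and let $e$ be the order of $B_0$ at $x$. Then $k_{x,1}$ and $Pe-k_{x,1}$ are the multiplicities of $x_j^*$ in $\alpha(y)$ and $\alpha'(y)$. Both are at least $3P$. In particular $e\ge6$, and $x_j$ lies in $E$.

The direct image of $\sgn$ from our component is a direct summand of $\W=\bigotimes_x\W_x$, where
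$$\W_x=\begin{cases}
\bigwedge^{k_{x,1}}\R_{x,1}\otimes\bigwedge^{k_x-k_{x,1}}(\R_x/\R_{x,1})&\text{if }x\in\{x_1,\dots,x_m\},\\[2pt]
\bigwedge^{k_x}\R_x&\text{otherwise.}
\end{cases}$$
By smooth base change along $V-\{0\}\to\PP$, the stalk $\mathcal K_y$ is a summand of the cohomology of $\W$ over $\oo[1/z]$. By the Hochschild--Serre spectral sequence for $\mathrm{Gal}(\bar\eta/\eta)$, it is enough to show that $\Psi_{B_0}(\W)$ vanishes in degrees less than $m$.

Let $\G$ be the tensor product of the $\W_x$ with $x\in E$. For every $\pi\mid P$, the sheaf $\G$ is pulled back from an \'etale neighborhood in $Y^\pi_{\deg E}$, over $z\ne0$. Indeed, the universal divisor splits into clusters on such a neighborhood, and the branch equations \eqref{branch} involve only the restriction of $\beta$ to $E^{(\pi)}+\infty$. The other factors of $\W$ belong to the good roots. By Lemma~\ref{simple}, on the Milnor fiber $\W$ is a direct sum of sheaves
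$$\G\otimes\AS(\phi/\epsilon),$$
with $\phi$ a phase as in \eqref{phase}.

Consider a summand for which some $c_\rho$ is nonzero, and take $\pi$ as in Proposition~\ref{crit}. By \eqref{small} and Proposition~\ref{model}(i), an \'etale neighborhood of $\beta_0$ maps smoothly to $Y^\pi_{\deg E}$. By Proposition~\ref{crit}, the differential of $\phi$ is nonzero on the vertical tangent space. So this map and $\phi$ together define a smooth map to $Y^\pi_{\deg E}\times\A^1$ near $\beta_0$. Our summand is the pullback of an external product with $\AS(x/\epsilon)$. Its nearby cycles vanish by Facts~\ref{kun} and~\ref{lau}.

The remaining summands are copies of $\G$. Take $\pi=1$, and write $E=E_0+E_1+\dots+E_m$, where $E_j$ is the part supported at $x_j$ for $j\ge1$. Proposition~\ref{model} and Fact~\ref{kun} express $\Psi_{B_0}(\G)$ as a tensor product of $m+1$ complexes in nonnegative degrees, one for each $E_j$. Applying Proposition~\ref{model}(i) to $E_j$ alone, for $j\ge1$, identifies the corresponding factor with $\Psi_{B_0}(\W_{x_j})$. By Lemma~\ref{mult}, this factor has no cohomology in degree zero. Hence the product lies in degrees at least $m$.
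\end{proof}

\begin{proof}[Proof of Theorem~\ref{van}]
Proposition~\ref{stalk} gives $H^i(Z,\mathcal K)=0$ for $i<m$. By Proposition~\ref{inj}, the same is true of $H^i(X,\sgn)$. Since $X$ is smooth and $\sgn$ is self-dual, the theorem follows from Poincar\'e duality.
\end{proof}

\section{Counting prime values}

We return to the field $\F_q$. Until Section~\ref{sec:end} we assume \eqref{E} and $q\ge(28d)^{360d^3}$. Set
$$\sigma_k=\sum_{B}\ \sum_{A\mid f(B)}\mu(A),$$
where $B$ and $A$ are monic, of degrees $N$ and $k$ respectively. Implied constants may depend on $f$ and $q$.

\subsection{Divisors of intermediate degree.}
To use Theorem~\ref{van} we need a bound on Betti numbers. We take it from Wan and Zhang, who refined earlier bounds of Katz \cite{Ka}.

\begin{fact}[{\cite[Section 1.3]{WZ}}]\label{betti}
Let $T\subset\A^h$ be defined over $\F_q$ by polynomials of degree at most $d$, and let $\Phi$ be a polynomial of degree at most $d$. Then
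$$\sum_i\dim H^i_c(T_\F,\AS(\Phi))\le3^{h+1}\binom{2h+1}{h+1}(2d+1)^h.$$
\end{fact}

For $d\ge3$ the right-hand side is at most $3(28d)^h$.

\begin{lemma}\label{middle}
If $N<k\le n/2$, then $\sigma_k=O\bigl(q^{N-N/(120d^2)}\bigr)$.
\end{lemma}

\begin{proof}
Let $T$ be the variety of tuples $(A,B,D,R_1,R_2,R_3)$ satisfying
$$AD=f(B),\qquad R_1R_2-AR_3=1.$$
Here $A$ and $B$ are monic as above, $\deg D\le n-k$, $\deg R_1,\deg R_2<k$, and $\deg R_3<k-1$. There are $N+n+3k\le3n$ coordinates, and the equations have degree at most $d$. Let $\Phi$ be the coefficient of $t^{k-1}$ in $R_1$.

The fiber of $T\to X_k$ is the group of units $R_1$ modulo $A$. If we order the roots $t_l$ of $A$, it becomes $\mathbb G_m^k$ with coordinates $R_1(t_l)/A'(t_l)$. The function $\Phi$ is the sum of these coordinates, and reordering the roots permutes them. The cohomology of $\AS$ on $\mathbb G_m$ with compact supports is one-dimensional and lies in degree one. By the K\"unneth formula and the sign rule,
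$$H^{i+k}_c(T_\F,\AS(\Phi))\cong H^i_c((X_k)_\F,\sgn).$$
So the Betti numbers of $\sgn$ on $X$ add up to at most $3(28d)^{3n}$.

Frobenius permutes the geometric components of the curve transitively. Hence every $\F_q$-point of $X_k$ lies in $X$. The trace of Frobenius on $\sgn$ at $(A,B)$ is $(-1)^k\mu(A)$. The trace formula, Deligne's bound on weights \cite[3.3.4]{De} and Theorem~\ref{van} now give
$$|\sigma_k|\le3(28d)^{3n}q^{N-m/2}\ll(28d)^{3dN}q^{N-N/(60d^2)}.$$
Our assumption on $q$ says that $(28d)^{3d}\le q^{1/(120d^2)}$.
\end{proof}

\subsection{The two main terms.}

\begin{proposition}\label{monic}
Suppose that $\mu(f(B))$ takes a single value $\varepsilon$ on the monic $B$ of degree $N$. The number of these $B$ with $f(B)$ irreducible is
$$(1-\varepsilon)\,\mathfrak S(f)\,q^N/n+O\bigl(q^{(1-\delta)N}\bigr).$$
\end{proposition}

\begin{proof}
For a squarefree polynomial of degree $n>0$, the sum $-\sum\mu(A)\deg A$ over its monic divisors equals $n$ if it is irreducible, and zero otherwise. So the required number is $-\frac1n\sum_kk\sigma_k$. Passing to complementary divisors gives $\sigma_{n-k}=\varepsilon\sigma_k$. By Lemma~\ref{middle}, the terms with $N<k<n-N$ are absorbed in the error.

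For $k\le N$, the polynomials $B$ are equidistributed modulo every $A$ of degree $k$. Thus $\sigma_k=q^{N-k}a_k$, where
$$H(y)=\sum_ka_ky^k=\prod_\wp\bigl(1-\omega(\wp)y^{\deg\wp}\bigr).$$
Raising to the power $P$ is a bijection modulo $\wp$, so $\omega(\wp)$ is also the number of roots of $g$. For almost all $\wp$, this is the number of primes of residue degree one over $\wp$ in the field $\F_q(t)[w]/(g)$. Therefore $H$ is the reciprocal of the zeta function of this field, multiplied by an Euler product that converges absolutely for $|y|<q^{-1/2}$. By Weil's theorem, $H$ is holomorphic in that disk and vanishes at $y=1/q$. By Abel's theorem, the value of $H(y)/(1-qy)$ at $y=1/q$ is $\mathfrak S(f)$. It follows that
$$\sum_{k\le N}a_kq^{-k}=O(q^{-N/3}),\qquad-\sum_{k\le N}ka_kq^{-k}=\mathfrak S(f)+O(q^{-N/3}).$$

The small divisors therefore contribute
$$-\sum_{k\le N}k\sigma_k=\mathfrak S(f)q^N+O(q^{2N/3}),$$
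and the large ones contribute
$$-\varepsilon\sum_{k\le N}(n-k)\sigma_k=-\varepsilon\,\mathfrak S(f)q^N+O(Nq^{2N/3}).$$
The two ranges are disjoint because $n\ge3N$.
\end{proof}

\subsection{Residue classes.}\label{sec:end}
It remains to remove the assumption \eqref{E}.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $f$ is irreducible, it is not a $p$-th power, so $\partial_tf\ne0$. Hence $f$ and $\partial_tf$ have only finitely many common zeros.

Let $M$ be as in Fact~\ref{period}, and call a class $B_0$ modulo $M$ admissible if $f(B_0)$ is prime to $M$. If we replace $M$ by a multiple, every admissible class splits into the same positive number of admissible classes. So $\Lambda_f(N)$ does not change for large $N$. We may therefore assume that $M$ is monic and vanishes at the $t$-coordinates of all common zeros of $f$ and $\partial_tf$. For large $N$, only admissible classes can give irreducible values.

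Fix an admissible class, represented by $B_0$ with $\deg B_0<\deg M$, and a leading coefficient $c\in\F_q^*$. Put
$$\tilde f(t,u)=f(t,cMu+B_0).$$
This polynomial is irreducible over $\F_q(t)$, and it is nonzero modulo every prime, so it is irreducible. It has the same $d$ and $P$ as $f$. It satisfies \eqref{E}, because $\partial_t\tilde f=(\partial_tf)(t,cMu+B_0)$ and $\tilde f$ has no zero over a root of $M$. Moreover
$$\mathfrak S(\tilde f)=\mathfrak S(f)\prod_{\wp\mid M}\bigl(1-\omega(\wp)/|\wp|\bigr)^{-1}.$$
By Fact~\ref{period}, the M\"obius function of $\tilde f$ takes a single value $\varepsilon=\pm1$ on the monic polynomials of degree $N-\deg M$. So Proposition~\ref{monic} applies to $\tilde f$.

The number of pairs $(B_0,c)$ is $(q-1)q^{\deg M}\prod_{\wp\mid M}(1-\omega(\wp)/|\wp|)$. The average of $1-\varepsilon$ over these pairs is $\Lambda_f(N)$. Summing over them gives the theorem.
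\end{proof}

\begin{proof}[Proof of Corollary~\ref{ex}]
The polynomials in question are the irreducible values of $f=u^p+t$ at monic $B$ of degree $N$. This $f$ satisfies \eqref{E}, and $\omega(\wp)=1$ for all $\wp$, so $\mathfrak S(f)=1$. The discriminant of $B^p+t$ is $\pm1$, which is a square because $q\equiv1\pmod4$. By the Pellet--Stickelberger formula \cite{Sw}, we get $\mu(B^p+t)=(-1)^{pN}=(-1)^N$. For even $N$ no value is irreducible. For odd $N$ we apply Proposition~\ref{monic} with $\varepsilon=-1$.
\end{proof}

\end{document}
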